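\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[british]{babel}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\hocolim}{\operatorname{hocolim}}

\title{Universal algebraic fibrations of high-dimensional hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d\geq 2$ we find infinitely many quasi-isometry classes of hyperbolic groups $G$ of cohomological dimension $d$ with the following property. For each $1\leq n<d$ and each infinite group $Q$ of type $F_{n+1}$, some finite-index subgroup of $G$ maps onto $Q$ with kernel of type $F_n$ but not $F_{n+1}$. The conditions on $n$ and $Q$ are necessary, and $G$ depends on neither. The groups $G$ are compact special.
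\end{abstract}

\maketitle

\section{Introduction}

Let us say that a group $G$ \emph{fibres over} a group $Q$ if there is an epimorphism $G\to Q$ with finitely generated kernel. For $Q=\Z$ this is an \emph{algebraic fibration}, the group-theoretic counterpart of a bundle over the circle. In high dimensions one wants the kernel to have stronger finiteness properties. For RFRS groups, theorems of Kielak \cite{Kie} and Fisher \cite{Fis} reduce the homological version of this problem, over a field and up to finite index, to the vanishing of $\ell^2$-Betti numbers. These theorems do not detect finite presentability, nor do they treat non-abelian bases. There, progress has come from examples.

Brady \cite{Bra} found a hyperbolic group of dimension $3$ that algebraically fibres with kernel of type $F_2$ but not $F_3$. Llosa Isenrich and Py \cite{LP} obtained kernels of type $F_n$ but not $F_{n+1}$ for every $n$, in complex hyperbolic lattices of dimension $2n+2$. Italiano, Martelli and Migliorini \cite{IMM} obtained a non-hyperbolic kernel of type $F$. Algebraically fibred hyperbolic groups exist in every cohomological dimension by work of Lafont, Minemyer, Sorcar, Stover and Wells \cite{LMSSW}, and Cashen, Dani, Schreve and Stark \cite{CDSS} showed that they form infinitely many quasi-isometry classes. Our starting point is the theorem of Italiano, Migliorini and Ng \cite{IMN} that, in every dimension $d\geq3$, infinitely many quasi-isometry classes of hyperbolic groups algebraically fibre with \emph{finitely presented} kernel. They leave open whether their method can reach type $F_3$.

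For other bases, the Rips construction \cite{Rips} gives a hyperbolic group that fibres over any given finitely presented group. It can be taken special \cite{HW}, or of large dimension \cite{Are}, but these constructions only ensure that the kernel is finitely generated. Kropholler and Llosa Isenrich \cite{KL} obtained finitely presented kernels over free abelian bases. In all of these results the hyperbolic group is built for one base and one finiteness property.

\medskip

We show that a single commensurability class can serve for every base and every finiteness length that its dimension allows.

\begin{maintheorem}\label{main}
For every $d\geq2$ there are infinitely many quasi-isometry classes of hyperbolic groups $G$ of cohomological dimension $d$ such that, for every infinite group $Q$ and every $n\geq1$, the following are equivalent.
\begin{enumerate}
\item Some finite-index subgroup of $G$ fibres over $Q$ with kernel of type $F_n$ but not $F_{n+1}$.
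\item $n<d$, and $Q$ is of type $F_{n+1}$.
\end{enumerate}
Each $G$ is the fundamental group of a compact special cube complex of dimension $d$.
\end{maintheorem}

The implication $(1)\Rightarrow(2)$ holds for every hyperbolic group of cohomological dimension $d$, so neither restriction can be relaxed. Taking $Q=\Z$ gives the following.

\begin{maincorollary}\label{cor:Z}
For every $d\geq 2$ there are infinitely many quasi-isometry classes of hyperbolic groups of cohomological dimension $d$ that admit, for each $1\leq n<d$, an algebraic fibration with kernel of type $F_n$ but not $F_{n+1}$.
\end{maincorollary}

The case $n=2$ recovers the main theorem of \cite{IMN}, and shows in every dimension that the kernel can fail to be of type $F_3$. Unlike the groups in \cite{IMN}, ours do not come as finite-index subgroups of right-angled Coxeter groups.

Since $G$ is independent of $Q$, it inherits the fibrations of all other groups of type $F_d$ at once. For example:

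\begin{maincorollary}\label{cor:BB}
Let $G$ be one of the groups in Theorem~\ref{main}, and let $L$ be any non-empty finite flag complex. Some finite-index subgroup of $G$ maps onto $\Z$ with a kernel $K$ such that, for all $1\leq n<d$ and all non-zero commutative rings $\Bbbk$:
\begin{itemize}
\item $K$ is of type $F_n$ if and only if $L$ is $(n-1)$-connected;
\item $K$ is of type $FP_n(\Bbbk)$ if and only if $\widetilde H_i(L;\Bbbk)=0$ for all $i<n$.
\end{itemize}
\end{maincorollary}

The proof has two parts. The first is a non-abelian relative of the game of Jankiewicz, Norin and Wise \cite{JNW}. It has a fixed finite set of moves, but it can be played on any finite flag complex $B$. It produces a finite cover of a fixed cube complex, together with a map to $B$ that we analyse by Morse theory \cite{BB}. A move acts trivially where it is unavailable, as in the canonical completion of \cite{HW}. Concurrent moves are ordered by a device borrowed from the bounded time-stamps of Israeli and Li \cite{IL}.

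The second part makes the fixed cube complex hyperbolic. As in the work of Gromov \cite{Gro} and Brady \cite{Bra}, we use covers branched in codimension two. Here they are iterated, and each branch locus is sparse and random. We distinguish quasi-isometry classes by conformal dimension, following \cite{CDSS,IMN}.

\subsection*{Structure of the paper}
\begin{itemize}
\item Section~\ref{sec:prelim} collects background and two connectivity lemmas.
\item Section~\ref{sec:game} describes the game, and shows that cube complexes with rich enough links virtually fibre over every group of type $F_d$.
\item Section~\ref{sec:branch} constructs such complexes with hyperbolic fundamental group.
\item Section~\ref{sec:proofs} proves the results stated above.
\item Section~\ref{sec:further} says what remains open.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Finiteness properties}
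A group is of type $F_n$ if and only if it acts freely and cocompactly on an $(n-1)$-connected CW complex. By convention, $(-1)$-connected means non-empty, and $(-2)$-connected is no condition. The next lemma is standard; see \cite[Section 7.2]{Geo} and \cite{Bie}.

\begin{lemma}\label{lem:ext}
Let $1\to K\to G\to Q\to1$ be exact. If $K$ and $Q$ are of type $F_n$, so is $G$. If $K$ is of type $F_{n-1}$ and $G$ is of type $F_n$, then $Q$ is of type $F_n$. The same holds with $FP_n(\Bbbk)$ in place of $F_n$.
\end{lemma}

\begin{lemma}\label{lem:fibre}
Let $n\geq1$, and let $f\colon E\to C$ be a map from a contractible CW complex to an $n$-connected simplicial complex. Suppose that the preimage $E_\sigma$ of each closed simplex $\sigma$ is a subcomplex, and that the pair $(E_\sigma,E_b)$ is $n$-connected for each vertex $b\in\sigma$. Then each $E_b$ is $(n-1)$-connected.
\end{lemma}

\begin{proof}
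We have $E\simeq\hocolim E_\sigma$, over the face poset of $C$. Let $\Pi$ be a functorial Postnikov section that kills the homotopy groups in degrees at least $n$. All the maps $\Pi E_\tau\to\Pi E_\sigma$ are weak equivalences. By the lemma that Quillen uses to prove his Theorem B \cite[\S1]{Qui},
\[\Pi E_b\longrightarrow\hocolim\Pi E_\sigma\longrightarrow C\]
is a homotopy fibre sequence. The maps $E_\sigma\to\Pi E_\sigma$ are $n$-connected, hence so is the map that they induce on homotopy colimits. Thus the middle term is $n$-connected, and the long exact sequence gives the result.
\end{proof}

\subsection{Cube complexes}
All our cube complexes are non-positively curved and have embedded cubes. We call an edge path a \emph{geodesic} if it lifts to a combinatorial geodesic in the universal cover. A path fails to be a geodesic exactly when it has a subpath $ewe'$ that bounds a \emph{ladder}: a strip of squares with one side $w$ and with $e,e'$ as its first and last rungs. This includes backtracks, for which $w$ is trivial.

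We call a cube complex \emph{special} if its hyperplanes are embedded and two-sided, and:
\begin{itemize}
\item[(S1)] distinct edges at a vertex are dual to distinct hyperplanes;
\item[(S2)] two edges at a vertex that are dual to crossing hyperplanes span a square there.
\end{itemize}
These conditions pass to covers, and they imply specialness in the sense of \cite{HW}.

An \emph{$N$-grid} in $X$ is a map $[0,N]^2\to X$ that takes unit squares isomorphically to squares, and whose rows and columns are geodesics. Parallel paths cross the same hyperplanes of the universal cover, so it is enough to check one row and one column.

\begin{theorem}[{see \cite[Section 3]{Gen}}]\label{thm:grids}
If $X$ is compact and has no $N$-grid for some $N$, then $\pi_1X$ is hyperbolic.
\end{theorem}

Fix $d\geq2$. A \emph{coloured graph} is a finite simplicial graph whose vertices have colours in $\{1,\dots,d\}$, with adjacent vertices coloured differently.

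\begin{definition}
Let $\Gamma$ be a coloured graph. A \emph{$\Gamma$-complex} is a compact connected cube complex in which each hyperplane has a \emph{label}, which is a vertex of $\Gamma$, and a \emph{tag}, taken from some finite set. Crossing hyperplanes must have adjacent labels, and hyperplanes with the same tag must have labels of the same colour. Edges inherit labels, colours and tags from their hyperplanes.

The complex is \emph{$r$-rich} if the following holds at each vertex. Given a set $S$ of at most $r$ edges with distinct tags, and a label $a$, there is an edge labelled $a$ whose tag does not occur in $S$, and which spans a square with every member of $S$ whose label is adjacent to $a$.
\end{definition}

A $\Gamma$-complex has dimension at most $d$. Richness passes to finite covers.

\subsection{Connectivity of links}
Consider a finite flag complex whose vertices have tags, and colours from a set of size $k\geq1$. Assume that adjacent vertices have different colours, and that vertices with the same tag have the same colour. Call the complex \emph{ample} if, for each set $S$ of at most $2k$ vertices with distinct tags and each colour $i$, some vertex of colour $i$ has a tag not occurring in $S$ and is adjacent to all members of $S$ of other colours.

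\begin{lemma}\label{lem:ample}
An ample complex on $k$ colours is $(k-2)$-connected.
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=1$ being clear. Choose a vertex $v_0$ of colour $k$. Its star is a contractible full subcomplex. Add the remaining vertices one at a time, in three batches:
\begin{enumerate}
\item those of colour $k$ whose tag differs from that of $v_0$;
\item those of other colours;
\item those with the same tag as $v_0$.
\end{enumerate}
It suffices to show that when $w$ is added, its link in the current full subcomplex is ample on the other $k-1$ colours.

Let $S$ be a set of at most $2k-2$ vertices of this link with distinct tags, and let $i$ be one of those colours. In the first two batches, $S\cup\{w,v_0\}$ has distinct tags, and we apply ampleness to it. The resulting vertex is already present: it is adjacent to $v_0$ if $i\neq k$, and it belongs to the first batch if $i=k$. In the third batch we apply ampleness to $S\cup\{w\}$. Here $i\neq k$, so again the resulting vertex is already present.
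\end{proof}

\begin{lemma}\label{lem:monotone}
Let $D$ be a finite simplicial complex. Suppose that each simplex $\tau$, including the empty one, is given a set $\G_\tau$ of vertices of $\Lk(\tau)$ that spans a $(d-2-|\tau|)$-connected full subcomplex of $\Lk(\tau)$. If $\G_{\tau'}\subseteq\G_\tau$ whenever $\tau\subseteq\tau'$, then $D$ is $(d-2)$-connected.
\end{lemma}

\begin{proof}
We show by downward induction on $|\tau|$ that every full subcomplex of $\Lk(\tau)$ containing $\G_\tau$ is $(d-2-|\tau|)$-connected. There is nothing to prove if $|\tau|\geq d$. Otherwise, start from $\G_\tau$ and add the other vertices $w$ one at a time. The link along which $w$ is attached is a full subcomplex of $\Lk(\tau\cup w)$ containing $\G_{\tau\cup w}$, so it is $(d-3-|\tau|)$-connected.
\end{proof}

\subsection{Conformal dimension}
The conformal dimension of the boundary of a hyperbolic group is finite. It is a quasi-isometry invariant, and it does not decrease along quasi-isometric embeddings \cite{MT}. Write $W_\Lambda$ for the right-angled Coxeter group of a graph $\Lambda$. For a prime $p$, let $\Lambda_p$ be the incidence graph of the projective plane over $\F_p$. It is bipartite of girth $6$.

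\begin{theorem}[\cite{CDSS}]\label{thm:CDSS}
The conformal dimension of $\partial W_{\Lambda_p}$ tends to infinity with $p$.
\end{theorem}

This combines the lower bound of \cite{CDSS} for graphs with $(n,m)$-branching and Proposition 6.3 of the same paper.

\section{A non-abelian game}\label{sec:game}

We will associate to each finite bipartite graph $\Lambda$ a coloured graph $\Gamma_\Lambda$ that contains $\Lambda$ as an induced subgraph. The graph $\Lambda$ is only needed later, to separate quasi-isometry classes. This section proves the following.

\begin{theorem}\label{thm:game}
Let $X$ be a $3d$-rich $\Gamma_\Lambda$-complex. Then $\pi_1X$ has cohomological dimension $d$. For every infinite group $Q$ of type $F_d$, some finite-index subgroup of $\pi_1X$ fibres over $Q$ with kernel of type $F_{d-1}$ but not $F_d$.
\end{theorem}

Informally, a state of the game consists of a memory, whose slots store vertices of a complex $B$, and of some pointers to slots. The highest of the slots pointed to determines a position in $B$. A move either rewrites an unused slot or shifts a pointer. The rules only ever ask whether two stored vertices are adjacent, and this is why they do not depend on $B$.

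\subsection{Slots and moves}
We need an order-like relation on a finite set with no top. Such digraphs are known to exist \cite{AHL}, and we include a short construction. An \emph{upper bound} for a set is an element $u$ with $v\prec u$ for all $v$ in the set.

\begin{lemma}\label{lem:stamps}
For every $s$ there is a finite set $U$ with a relation $\prec$ that has no directed cycle of length at most $3$, and in which every set of at most $s$ elements has an upper bound.
\end{lemma}

\begin{proof}
Fix more than $(s+1)(s^2+s)$ names. Let $U$ consist of the triples $(a,A_1,A_2)$, where $a$ is a name and $A_1\subseteq A_2$ are sets of names other than $a$, with $|A_1|\leq s$ and $|A_2|\leq s^2+s$. Put
\[(a,A_1,A_2)\prec(a',A_1',A_2')\quad\text{if}\quad a\in A_1',\ \ A_1\subseteq A_2',\ \ a'\notin A_2.\]
If $u'$ is reached from $u$ in one or two steps, then $a\in A_2'$, so $u'\neq u$ and $u'\not\prec u$. This excludes short cycles. Given at most $s$ triples, let $A_1'$ be the set of their names, and let $A_2'$ be the union of $A'_1$ with their sets $A_1$. Choose $a'$ outside $A_2'$ and outside all their sets $A_2$. Then $(a',A_1',A_2')$ is an upper bound.
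\end{proof}

Set
\[m=d2^d+3d^2+1,\qquad q=2^d+4d+1,\qquad q'=m+d(q+5),\]
and take $U$ from Lemma~\ref{lem:stamps} with $s=m+4d+q'$. Its elements are called \emph{slots}. Any set of pairwise comparable slots is linearly ordered by $\prec$, and an upper bound for a set never belongs to that set. A \emph{list} is a tuple $x\in U^m$ whose entries are pairwise comparable, hence distinct. Its greatest entry is its \emph{leader} $\ell(x)$.

\begin{definition}
A \emph{move} has a \emph{box} $P=P_1\times\dots\times P_m\subseteq U^m$, and is of one of three kinds.
\begin{itemize}
\item The \emph{null move} has all $P_l$ empty.
\item An \emph{edit} is given by a slot $v$ and a parity $\varepsilon\in\{0,1\}$. Its box is $(U\setminus\{v\})^m$.
\item A \emph{jump} is given by an index $j$, a box with $P_j=\{u,u'\}$ and $u\prec u'$, a graph $\Delta$ on a set $V$ of at most $q$ slots, and a clique $A$ of $\Delta$. We call $u'$ its \emph{head}. We require:
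\begin{itemize}
\item[(J1)] if $x\in P$ is a list, then exchanging $u$ and $u'$ in entry $j$ gives a list $x'$, and either $\ell(x)=\ell(x')$ or both leaders lie in $A$;
\item[(J2)] for all but at most $d$ indices $l$, the set $P_l$ contains every upper bound of $\{u,u'\}$.
\end{itemize}
\end{itemize}
Two moves are \emph{independent} if one of the following holds:
\begin{enumerate}
\item[(a)] their boxes are disjoint;
\item[(b)] both are jumps, and their graphs disagree on some pair of common vertices;
\item[(c)] both are jumps, with indices $j\neq j'$ and boxes $P,P'$ such that $P_j\subseteq P'_j$ and $P'_{j'}\subseteq P_{j'}$;
\item[(d)] they are edits of different slots;
\item[(e)] one is an edit of $v$, and the other is a jump with $v\notin V\cup\{u,u'\}$.
\end{enumerate}
\end{definition}

There are finitely many moves. Note that the index $j$ of a jump is always one of the exceptions in (J2).

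The vertices of $\Gamma_\Lambda$ are the pairs (move, colour), together with the vertices of $\Lambda$. The latter are coloured $1$ and $2$ according to the bipartition, and they all stand for the null move. Two vertices of $\Lambda$ are adjacent when they are adjacent in $\Lambda$. Any other two vertices are adjacent when their colours differ and their moves are independent.

\subsection{Playing the game}
Let $B$ be a finite connected flag complex, with vertices numbered $1,\dots,N$. A \emph{state} is a pair $(x,\xi)$, where $x$ is a list and $\xi\colon U\to B^{(0)}$ is any function. We call $\xi(v)$ the \emph{content} of $v$. The \emph{position} of the state is $\xi(\ell(x))$.

A move is \emph{enabled} at $(x,\xi)$ if $x$ lies in its box. For a jump we also require that two slots of $V$ are adjacent in $\Delta$ exactly when their contents are equal or adjacent in $B$. Moves act on states as follows.
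\begin{itemize}
\item A move fixes every state at which it is not enabled.
\item An enabled edit changes $\xi(v)$ by the involution of $\{1,\dots,N\}$ that exchanges $i$ and $i+1$ for all $i<N$ of parity $\varepsilon$.
\item An enabled jump replaces $x$ by $x'$.
\end{itemize}
Each move is an involution that preserves the set on which it is enabled. Independent moves commute, and each preserves the set on which the other is enabled. Indeed, in cases (a) and (b) these two sets are disjoint. In the other cases the two moves change different coordinates, and neither affects the conditions of the other.

Now let $X$ be a $3d$-rich $\Gamma_\Lambda$-complex. The action of the moves defines a finite cover $Y\to X$, possibly disconnected. Its vertices are the triples $(z,x,\xi)$ with $z\in X^{(0)}$, and crossing an edge applies the move of that edge to the state $(x,\xi)$.

On a cube $\tau$ of $Y$, the move of each edge is enabled either at all vertices or at none. The enabled jumps are pairwise related by (c), so the lists on $\tau$ form a product
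\[L(\tau)=L_1\times\dots\times L_m\]
of sets with one or two elements. The slots in $\bigcup L_l$ are pairwise comparable. Their contents are constant on $\tau$, since an enabled edit changes a slot that lies in none of these lists.

\begin{lemma}\label{lem:simplex}
The positions of the vertices of a cube lie in a simplex of $B$.
\end{lemma}

\begin{proof}
Let $t$ be the greatest slot in $\bigcup L_l$. If $t$ occurs in every list on the cube, then the position is constant. Otherwise $t$ is the head of an enabled jump. Every vertex of the cube lies on an edge that performs this jump, and exactly one end of that edge has leader $t$. By (J1), all leaders on the cube lie in the clique $A$ of the jump. Their contents are therefore pairwise equal or adjacent, and $B$ is flag.
\end{proof}

Extend the position to a map $f\colon Y\to B$ that is multi-affine on each cube. For a closed simplex $\sigma$, the preimage $Y_\sigma=f^{-1}(\sigma)$ is the union of the cubes all of whose vertices have position in $\sigma$.

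\begin{proposition}\label{prop:morse}
For each vertex $b$ of each simplex $\sigma$, the pair $(Y_\sigma,Y_b)$ is $(d-1)$-connected.
\end{proposition}

\begin{proof}
Order the vertices of $Y_\sigma$ outside $Y_b$ so that
\[\varphi=\sum_{v\in U}|\xi(v)-b|\]
is non-decreasing. Add them to $Y_b$ one at a time, each with the cubes whose other vertices are already present. The cubes added with a vertex $y$ form a subcomplex $D\subseteq\Lk(y)$, and adding $y$ attaches a cone on $D$. So it suffices to prove that $D$ is $(d-2)$-connected. We identify a simplex of $D$ with a set of edges at $y$, and also with the cube that they span. Let $(x,\xi)$ be the state at $y$.

For $\tau\in D$ we will define a set $\G_\tau$ of edges at $y$, each of which spans a larger cube with $\tau$. These sets will decrease as $\tau$ increases, and for $|\tau|<d$ they will satisfy:
\begin{enumerate}
\item[(i)] if $\rho\subseteq\G_\tau$ spans a cube, then $\tau\cup\rho\in D$;
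\item[(ii)] for each $S\subseteq\G_\tau$ with $|S|\leq2d$ there is a move, independent of all the moves in $\tau\cup S$, such that every edge at $y$ that performs it and spans a larger cube with $\tau$ lies in $\G_\tau$.
\end{enumerate}
This is enough. By (i), $\G_\tau$ spans a flag complex in the link of $\tau$ in $D$. By (ii) and richness, applied to $\tau\cup S$, this complex is ample on the $d-|\tau|$ colours that do not occur in $\tau$. Lemmas~\ref{lem:ample} and~\ref{lem:monotone} then show that $D$ is $(d-2)$-connected.

\smallskip
\emph{Case 1: more than $q'$ slots have content different from $b$.}
Let $\G_\tau$ consist of the edges that span a larger cube with $\tau$ and perform an edit that decreases $\varphi$ at $y$. Such an edit decreases $\varphi$ at every vertex of $\tau$, and it does not change the position. The edits in a cube act on distinct slots, so (i) follows.

For (ii), choose a slot $v$ with $\xi(v)\neq b$ that is not an entry of $x$, is not the slot of any edit in $\tau\cup S$, and is not in $V\cup\{u,u'\}$ for any jump in $\tau$. At most $m+3d+d(q+2)=q'$ slots are excluded, so this is possible. One of the two edits of $v$ decreases $\varphi$, and it is independent of $\tau\cup S$ by (a), (d) and (e).

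\smallskip
\emph{Case 2: at most $q'$ slots have content different from $b$.}
We first record why each disabled move $\beta$ in $\tau$ is disabled.
\begin{itemize}
\item If the box of $\beta$ misses $L(\tau)$, then the two products are disjoint in some coordinate. Choose such a coordinate, and call it a \emph{witness index}.
\item Otherwise $\beta$ is a jump whose condition on contents fails at some vertex of $\tau$. The box of an enabled edit in $\tau$ contains $L(\tau)$, so that edit is related to $\beta$ by (e). Hence the condition also fails at $y$. Choose a pair of slots on which it fails, and call them \emph{witness slots}. No enabled edit in $\tau$ acts on them.
\end{itemize}
Let $J(\tau)$ be the set of witness indices, and let $J^*(\tau)$ be the union of the sets $J(\tau')$ over all faces $\tau'\subseteq\tau$. Then $|J(\tau)|\leq|\tau|$ and $|J^*(\tau)|\leq d2^d$.

Let $\G_\tau$ consist of the edges that span a larger cube with $\tau$ and perform a jump such that:
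\begin{itemize}
\item it is enabled at $y$, and its index is not in $J^*(\tau)$;
\item its head has content $b$, and is an upper bound for $\bigcup L_l$.
\end{itemize}
These sets decrease with $\tau$. If $\rho\subseteq\G_\tau$ spans a cube, then at each vertex of $\tau\cup\rho$ outside $\tau$ the leader is the head of a jump in $\rho$. So the position there is $b$, which proves (i).

For (ii), let $H$ be the set of heads of the jumps in $S$, and let $H_l$ be the set of heads of those with index $l$. Choose an index $j\notin J^*(\tau)$ that is not an exception in (J2) for any jump in $\tau\cup S$. This is possible because $m>d2^d+3d^2$. Put $u=x_j$, so that $L_j=\{u\}$. Let $u'$ be an upper bound for the union of $\bigcup L_l$, of $H$, of the slots of the edits in $\tau$, and of the slots with content other than $b$. This union has at most $s$ elements. In particular $\xi(u')=b$. Define
\[
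P_l=\begin{cases}
\{u,u'\}&\text{if }l=j,\\
L_l&\text{if }l\in J(\tau),\\
L_l\cup H_l\cup\{\text{upper bounds of }\{u,u'\}\}&\text{otherwise.}
\end{cases}
\]
Let $A$ consist of $u'$, of $H$, and of the leaders of the lists on $\tau$. Let $V$ be the union of $A$ with the witness slots, so that $|V|\leq q$. Join two slots of $V$ in $\Delta$ when their contents at $y$ are equal or adjacent. All contents of $A$ lie in $\sigma$, so $A$ is a clique.

These data define a jump. Condition (J2) holds because $|J(\tau)|<d$. For (J1), take a list in $P$. Each entry other than the $j$th is comparable with both $u$ and $u'$, so the exchange gives a list. If some entry is an upper bound of $\{u,u'\}$, the two leaders agree. Otherwise the list containing $u'$ has leader $u'$. The list containing $u$ then either has an entry in $H$, in which case its leader is in $H$, or it is a list on $\tau$. In both cases the two leaders lie in $A$.

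This jump is enabled at $y$, and it meets the conditions in the definition of $\G_\tau$. It remains to check independence.
\begin{itemize}
\item A disabled move in $\tau$ is independent of it by (a) or (b), thanks to its witness.
\item An enabled jump in $\tau\cup S$ is independent of it by (c). The box of that jump contains $u$ and $u'$ in coordinate $j$, by the choice of $j$ and $u'$. Conversely, if its index is $l$, then its two slots lie in $P_l$; for jumps in $S$ this uses $l\notin J(\tau)$.
\item An enabled edit in $\tau$ is independent of it by (e). Its slot is not in $\bigcup L_l$, is not a witness slot, and is not $u'$. It is not in $H$ either, because the edit is related by (e) to each jump in $S$.
\end{itemize}
This proves (ii).
\end{proof}

\begin{lemma}\label{lem:components}
Each $Y_b$ has at most $C=|X^{(0)}|\,|U|^m$ components. In particular, the bound is independent of $B$.
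\end{lemma}

\begin{proof}
By richness, every move can be performed at every vertex. Starting from a vertex of $Y_b$, use edits to set the content of every slot outside the list to $b$. Then, for $j=1,\dots,m$ in turn, perform the jump of index $j$ constructed in Case~2 with $\tau=S=\varnothing$ and $\sigma=\{b\}$, and edit the vacated slot to $b$. The position remains $b$ throughout, and we end at a vertex where $\xi$ is constantly $b$. There are at most $C$ such vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:game}]
Choose $k$ with $2^k>C$. Since $Q^k$ is of type $F_d$, there is a finite flag complex $B$ with $\pi_1B=Q^k$ whose universal cover $\widetilde B$ is $(d-1)$-connected. Let $Y^0$ be a component of the resulting cover $Y$, and put $G'=\pi_1Y^0$.

Lift $f$ to a map $E\to\widetilde B$, where $E$ is the universal cover of $Y^0$. Connectivity of pairs is inherited by covers. So Proposition~\ref{prop:morse} and Lemma~\ref{lem:fibre} show that $E_{\tilde b}$ is $(d-2)$-connected for every vertex $\tilde b$ of $\widetilde B$. The kernel $K_0$ of $f_*\colon G'\to Q^k$ acts freely on $E_{\tilde b}$, and the quotient is a component of $Y_b$, where $b$ is the image of $\tilde b$. Hence $K_0$ is of type $F_{d-1}$.

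Lifts of $b$ in different $f_*(G')$-orbits give different components of $Y_b$. By Lemma~\ref{lem:components}, the index of $f_*(G')$ in $Q^k$ is at most $C$. If $f_*(G')$ projected to a proper subgroup of every factor, this index would be at least $2^k$. So one of the projections gives an epimorphism $G'\to Q$. Its kernel $K$ contains $K_0$, and $K/K_0$ has finite index in $Q^{k-1}$. By Lemma~\ref{lem:ext}, $K$ is of type $F_{d-1}$.

Finally, consider the $d$-cubes of $Y^0$ whose edges all have labels of the form (null move, colour). They exist by richness. Let $Y^1$ be a component of their union. Applying richness repeatedly shows that each $(d-1)$-cube of $Y^1$ lies in more than $2d$ of its $d$-cubes. So $Y^1$ has more $d$-cubes than $(d-1)$-cubes, and it carries a non-zero $d$-cycle. As $Y^0$ is aspherical of dimension $d$, the groups $G'$ and $\pi_1X$ have cohomological dimension $d$.

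The state is constant on $Y^1$, so $Y^1$ lifts to $E/K$, where it has infinitely many disjoint $Q$-translates. Thus $H_d(K;\mathbb Q)$ is infinite-dimensional, and $K$ is not of type $F_d$.
\end{proof}

\section{The branching procedure}\label{sec:branch}

This section supplies hyperbolic complexes to which Theorem~\ref{thm:game} applies.

\begin{theorem}\label{thm:branch}
For every coloured graph $\Gamma$ and every $r$, there is a special $r$-rich $\Gamma$-complex with hyperbolic fundamental group.
\end{theorem}

We remove large grids in finitely many rounds. Each round is a branched double cover that involves two colours. Its branch locus must meet all the large grids that we are trying to remove. It must also be sparse enough not to recreate grids that were removed earlier.

\subsection{Choosing the branch locus}

\begin{lemma}\label{lem:collar}
For every $R$, a compact special cube complex has a finite cover in which no geodesic of length at most $R$ crosses a hyperplane twice.
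\end{lemma}

\begin{proof}
Let $W$ be the right-angled Coxeter group with one generator for each hyperplane, in which generators commute when their hyperplanes cross. A geodesic reads a reduced word in $W$. Otherwise the word would have a subword $hwh$ in which every letter of $w$ commutes with $h$, and (S2) and (S1) would give a ladder.

Since $W$ is residually finite, it has a finite quotient $\overline W$ into which the ball of radius $R$ injects. Take a component of the corresponding cover, whose vertices are pairs $(z,g)$ with $g\in\overline W$. To an edge at $(z,g)$ that reads $h$, assign the element $ghg^{-1}\in\overline W$. This assignment is constant on hyperplanes of the cover. If the first and last edges of a geodesic of length at most $R$ were dual to the same hyperplane, then it would read a reduced word $hwh$ with $hwh=w$ in $\overline W$. This contradicts the choice of $\overline W$.
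\end{proof}

For a vertex $u$ of a graph, let $E(u)$ be the set of edges at $u$. A path is \emph{reduced} if it has no backtracks. Distances in a product of graphs are measured in its $1$-skeleton.

\begin{lemma}\label{lem:hit}
Let $\Theta,\Theta'$ be finite connected graphs, let $c$ be an $\F_2$-valued function on pairs consisting of an edge of each, and let $R\geq2$. After passing to finite covers of girth greater than $R$, and pulling back $c$, we can find:
\begin{itemize}
\item a set $Z$ of vertices of $\Theta\times\Theta'$, at pairwise distance greater than $R$;
\item for each $v=(u,u')\in Z$, a function $\kappa_v\colon E(u)\times E(u')\to\F_2$ that differs from $c$ in at most one entry;
\item an integer $L$;
\end{itemize}
with the following property. Any reduced paths $\alpha$ in $\Theta$ and $\alpha'$ in $\Theta'$ of length $L$ have interior vertices $u,u'$ such that $v=(u,u')\in Z$ and
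\begin{equation}\label{eq:hit}
\sum_{a,a'\in\{1,2\}}\kappa_v(\epsilon_a,\epsilon'_{a'})=1,
\end{equation}
where $\epsilon_1,\epsilon_2$ are the edges of $\alpha$ at $u$, and $\epsilon_1',\epsilon_2'$ are the edges of $\alpha'$ at $u'$.
\end{lemma}

\begin{proof}
Let $\delta\geq2$ bound the valences. Let $\nu$ bound the number of vertices in a ball of radius $2R$ in any product of two graphs of valence at most $\delta$. Take $L>R$ large in terms of $\delta$ and $\nu$, and pass to covers of girth greater than $L$.

Independently for each vertex $v$ of the product, mark $v$ with probability $1/2$, and choose $\kappa_v$ uniformly among the at most $\delta^2+1$ allowed functions. Let $Z$ be the set of marked vertices that have no other marked vertex within distance $R$.

Fix $\alpha$ and $\alpha'$. At each of the $(L-1)^2$ pairs of interior vertices, some allowed function satisfies \eqref{eq:hit}. So each pair succeeds with probability at least $\eta=2^{-\nu}/(\delta^2+1)$. At least $(L-1)^2/\nu$ of these pairs are at mutual distance greater than $2R$, and they succeed independently. Hence $(\alpha,\alpha')$ fails with probability at most
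\[(1-\eta)^{(L-1)^2/\nu}.\]
This event depends only on the choices within distance $R$ of $\alpha\times\alpha'$. It therefore shares random variables with at most $\nu(L+1)^4\delta^{2L}$ such events. For large $L$ the product of these two bounds is less than $1/4$. By the Lov\'asz Local Lemma \cite[Chapter 5]{AS}, with positive probability no pair of paths fails.
\end{proof}

\subsection{One round of branching}
The input is a special $\Gamma$-complex $X$, two colours $i\neq j$, an integer $R\geq 2$, and a symmetric $\F_2$-valued function $c$ on pairs of tags.

First replace $X$ by the cover from Lemma~\ref{lem:collar}. The hyperplanes of colour $i$ are disjoint and two-sided. They give a map from $X$ to their dual graph $\Theta$, which collapses the edges of all other colours. Define $\Theta'$ in the same way from the colour $j$. The edges of these graphs have tags, so we may apply Lemma~\ref{lem:hit} to $c$. Put $\kappa_v=0$ for $v\notin Z$.

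Next pass to the mod $2$ homology covers of the two graphs given by that lemma. Pull back $Z$ and the functions $\kappa_v$, and keep the same notation. The conclusions of the lemma still hold, since the girths exceed $R$. We claim that there is now an $\F_2$-valued function $\omega$ on pairs of edges such that, at every vertex $v=(u,u')$,
\begin{equation}\label{eq:omega}
\omega(\epsilon,\epsilon')=\kappa_v(\epsilon,\epsilon')+\mu_v(\epsilon)+\mu'_v(\epsilon')
\qquad\text{on }E(u)\times E(u')
\end{equation}
for some functions $\mu_v$ and $\mu_v'$.

To see this, consider a half-edge $(u,\epsilon)$ in one of the graphs before we took homology covers. Its indicator is a $1$-cochain on the barycentric subdivision. In the homology cover this cochain has a primitive $\chi_{u,\epsilon}$, which we evaluate at the midpoints of edges. On the edges at any given vertex, $\chi_{u,\epsilon}$ is a constant plus the indicator of the half-edge lying over $(u,\epsilon)$, if there is one. So \eqref{eq:omega} holds for
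\[\omega=\sum_{v=(u,u')}\ \sum_{\epsilon\in E(u),\,\epsilon'\in E(u')}\kappa_v(\epsilon,\epsilon')\,\chi_{u,\epsilon}\otimes\chi_{u',\epsilon'},\]
where the sums run over the graphs before covering.

Replace $X$ by a component of the cover pulled back from the new graphs. We now have a map $X\to\Theta\times\Theta'$, and geodesics of length at most $R$ project to reduced paths in both factors.

Define a square complex $T\to\Theta\times\Theta'$ as follows.
\begin{itemize}
\item Over a vertex of $Z$ there is one vertex. Over any other vertex $v$ there are two, $(v,0)$ and $(v,1)$.
\item Over each edge there are two edges, distinguished by their \emph{sheet} in $\F_2$. If $v=(u,u')\notin Z$, the edge of sheet $a$ over $\epsilon\times u'$ is attached to $(v,a+\mu_v(\epsilon))$, and the edge of sheet $a'$ over $u\times\epsilon'$ is attached to $(v,a'+\mu'_v(\epsilon'))$.
\item Over $\epsilon\times\epsilon'$ there is one square for each pair $(a,a')$ with
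\begin{equation}\label{eq:sheet}
a+a'=\omega(\epsilon,\epsilon').
\end{equation}
Its two sides parallel to $\epsilon$ have sheet $a$, and the other two have sheet $a'$. These sides close up by \eqref{eq:omega}.
\end{itemize}
The output of the round is a component $X'$ of the fibre product $X\times_{\Theta\times\Theta'}T$, with labels and tags pulled back from $X$. Call a vertex of $X'$ \emph{branched} if it lies over $Z$.

Edges of $X'$ of colour $i$ or $j$ have a sheet, which is constant on hyperplanes. At an unbranched vertex, $X'\to X$ is an isomorphism on links. At a branched vertex, each edge of colour $i$ or $j$ has two lifts, one on each sheet, and every other edge has one lift. At any vertex, a set of edges spans a cube exactly when their images do and, if both colours $i$ and $j$ occur, \eqref{eq:sheet} holds. It follows that the links are flag, and that (S1) and (S2) are inherited from $X$. So $X'$ is a special $\Gamma$-complex.

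Let $I,J$ be disjoint sets of colours. Say that $(I,J)$ is \emph{$N$-bounded} in a complex if there is no $N$-grid whose horizontal colours lie in $I$ and whose vertical colours lie in $J$. This is unaffected by passing to covers, and it is automatic if $I$ or $J$ is empty.

\begin{lemma}\label{lem:round}
Suppose that $R=3N+1$, and let $L$ be as in Lemma~\ref{lem:hit}.
\begin{enumerate}
\item Every pair that is $N$-bounded in $X$ is $3N$-bounded in $X'$.
\item If $i\in I$ and $j\in J$, and both $(I\setminus\{i\},J)$ and $(I,J\setminus\{j\})$ are $N$-bounded in $X$, then $(I,J)$ is $3NL$-bounded in $X'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with an observation.
\begin{itemize}
\item[$(*)$] A geodesic in $X'$ projects to a geodesic in $X$ if it has no branched interior vertex, or if it has no edge of colour $i$ or $j$.
\end{itemize}
Indeed, a ladder for the projection would lift one square at a time. In the first case this is because the relevant links map isomorphically. In the second case the rungs have a colour other than $i$ and $j$, so they lift uniquely and \eqref{eq:sheet} imposes no condition.

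(1) Let $\gamma$ be a geodesic of length $3N$ in $X'$. By $(*)$, a subpath between two consecutive branched vertices of $\gamma$ projects to a geodesic in $X$, hence to reduced paths in $\Theta$ and $\Theta'$. Its endpoints lie over points of $Z$ at distance at most $R$, and these points must coincide. Since the girths exceed $R$, both reduced paths are trivial. So $\gamma$ has no edge of colour $i$ or $j$ between its first and last branched vertices.

Thus $\gamma$ splits into at most three pieces to which $(*)$ applies. It therefore has a subpath of length $N$ that projects to a geodesic. Applying this to a row and a column of a $3N$-grid in $X'$ produces an $N$-grid in $X$, with no new horizontal or vertical colours.

(2) Suppose that $X'$ has a $3NL$-grid with colours in $(I,J)$. By (1), any $3N$ consecutive horizontal edges include one of colour $i$, and any $3N$ consecutive vertical edges include one of colour $j$. All rows project to the same path $\alpha$ in $\Theta$, and all columns to the same path $\alpha'$ in $\Theta'$. Both paths have length at least $L$.

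We claim that $\alpha$ is reduced. Take a horizontal segment that begins and ends with successive edges of colour $i$. It has length at most $R$, and in each row its interior vertices lie over a single vertex of $\Theta\times\Theta'$. Two rows separated by an edge of colour $j$ give adjacent vertices of $\Theta\times\Theta'$, which cannot both lie in $Z$. In one of these rows $(*)$ applies to the segment, so its projection to $\Theta$ is reduced. This proves the claim. In the same way, $\alpha'$ is reduced.

Lemma~\ref{lem:hit} now gives edges $\epsilon_1,\epsilon_2$ of $\alpha$ and $\epsilon_1',\epsilon_2'$ of $\alpha'$ that satisfy \eqref{eq:hit}. They correspond to two vertical and two horizontal strips of squares in the grid, and each strip has a well-defined sheet. Add up \eqref{eq:sheet} over the four squares where these strips meet. We find that the four values of $\omega$ sum to $0$. By \eqref{eq:omega}, so do the four values of $\kappa_v$. This contradicts \eqref{eq:hit}.
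\end{proof}

\subsection{Iterating}

\begin{proof}[Proof of Theorem~\ref{thm:branch}]
List the pairs of disjoint non-empty sets of colours as
\[(I_1,J_1),\ \dots,\ (I_M,J_M),\]
in order of non-decreasing $|I|+|J|$.

Choose a finite set of tags for each colour, and symmetric $\F_2$-valued functions $c_1,\dots,c_M$ on pairs of tags, with the following property.
\begin{itemize}
\item[$(\dagger)$] Fix a colour and at most $r$ tags $t'$ of other colours. Every prescription of the values $c_k(t,t')$, for all $k$ and all these $t'$, is met by more than $M+r$ tags $t$ of the fixed colour.
\end{itemize}
If the sets of tags have the same large size, then uniformly random functions have this property with high probability. Indeed, the tags $t$ meet a given prescription independently, each with probability at least $2^{-Mr}$, and there are only polynomially many prescriptions.

Let $X_0$ be the following subcomplex of a cube. The cube has one coordinate for each pair (label, tag of the same colour), and $X_0$ consists of the faces whose directions have pairwise adjacent labels. This is a special $\Gamma$-complex.

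We construct $X_1,\dots,X_M$ so that the first $k$ pairs are bounded in $X_k$. Given $X_{k-1}$, let $N$ be a common bound for the first $k-1$ pairs. Perform a round with any $i\in I_k$ and $j\in J_k$, with $R=3N+1$, and with $c=c_k$. By Lemma~\ref{lem:round}, the output $X_k$ is as required. The horizontal and vertical colours of any grid are disjoint, so $X_M$ has no large grids. By Theorem~\ref{thm:grids}, $\pi_1X_M$ is hyperbolic.

It remains to check richness. Take a vertex of $X_k$, a set $S$ of at most $r$ edges there with distinct tags, and a label $a$. Call a tag $t$ of the colour of $a$ \emph{suitable} if some edge with label $a$ and tag $t$ spans a square with every member of $S$ whose label is adjacent to $a$. Write $t_e$ for the tag of $e\in S$. We claim that one can prescribe some of the values $c_1(t,t_e),\dots,c_k(t,t_e)$ so that all but at most $k$ of the tags meeting the prescription are suitable.

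In $X_0$ every tag is suitable. In a round, links change only at branched vertices, so consider one, lying over $v\in Z$. The members of $S$ have distinct tags, and we apply the inductive hypothesis to their images. If $a$ has colour neither $i$ nor $j$, then suitable tags remain suitable.

Suppose that $a$ has colour $i$; the case of $j$ is symmetric. Take an edge that shows $t$ to be suitable downstairs, say over the edge $\epsilon$ of $\Theta$, and lift it to the sheet $\mu_v(\epsilon)$. Let $e\in S$ have colour $j$, label adjacent to $a$, and sheet $a_e$, and let it lie over $\epsilon_e'$. By \eqref{eq:omega} and \eqref{eq:sheet}, the lift spans a square with $e$ exactly when
\[\kappa_v(\epsilon,\epsilon'_e)=a_e+\mu'_v(\epsilon'_e).\]
Since $\kappa_v$ differs from $c_k$ in at most one entry, there is at most one tag $t$ for which the left-hand side can differ from $c_k(t,t_e)$. The tags $t_e$ are distinct, so we may prescribe $c_k(t,t_e)$ to be the right-hand side for every such $e$. This proves the claim.

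For $k=M$, property $(\dagger)$ gives more than $r$ suitable tags. One of them does not occur in $S$, so $X_M$ is $r$-rich.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Quasi-isometry classes}
Richness alone is enough to embed the Coxeter groups of Theorem~\ref{thm:CDSS} coarsely.

\begin{lemma}\label{lem:embed}
Let $\Lambda$ be a bipartite graph of girth at least $6$ with at most $r$ vertices, and let $X$ be an $r$-rich $\Gamma_\Lambda$-complex. Then the Davis complex $\Sigma$ of $W_\Lambda$ embeds as a convex subcomplex of the universal cover of $X$.
\end{lemma}

\begin{proof}
The edges of $\Sigma$ are labelled by vertices of $\Lambda$. We construct a cubical map $\Sigma\to X$ that preserves labels. Since $\Lambda$ is an induced subgraph of $\Gamma_\Lambda$, any such map is a local isometry, and so it lifts to a convex embedding.

Treat the vertices $g$ of $\Sigma$ in order of word length. At $g$ we define the map on all edges and squares whose lowest vertex is $g$, and we ensure that the edges at $g$ receive distinct tags. The edges at $g$ whose images are already defined are the descending ones, and those that span a square with a descending one. Call these \emph{old}. The descending edges form a clique in $\Lambda$. Since $\Lambda$ has no triangles, each old ascending edge was defined by exactly one earlier square.

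Two old ascending edges cannot span a square, as $\Lambda$ would then have a cycle of length at most $4$. So every square spanned by two old edges has already been mapped. Moreover, two distinct old edges of the same colour both span squares with the descending edge of the other colour. They are therefore parallel to distinct edges at an earlier vertex, and have distinct tags.

Now choose images for the remaining edges at $g$ one at a time, using richness. We can keep the tags distinct, and make edges with adjacent labels span squares. This defines the map on the squares with lowest vertex $g$. The far ends of the new edges, and the upper sides and top vertices of the new squares, have not occurred before, so there is no conflict.
\end{proof}

\subsection{Finiteness properties of the kernels}

\begin{proof}[Proof of Theorem~\ref{main}]
For a prime $p$, let $r$ be the larger of $3d$ and the number of vertices of $\Lambda_p$. Theorem~\ref{thm:branch} gives a special $r$-rich $\Gamma_{\Lambda_p}$-complex whose fundamental group $G_p$ is hyperbolic. By Theorem~\ref{thm:game}, $G_p$ has cohomological dimension $d$. By Lemma~\ref{lem:embed} and Theorem~\ref{thm:CDSS}, the conformal dimensions of the boundaries $\partial G_p$ are unbounded. So these groups fall into infinitely many quasi-isometry classes. Let $G$ be any one of them.

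Assume (1). Finite-index subgroups of $G$ are of type $F$, so $Q$ is of type $F_{n+1}$ by Lemma~\ref{lem:ext}. A group of type $F_d$ and of cohomological dimension at most $d$ is of type $F_\infty$, so $n<d$.

Assume (2). If $n=d-1$, then Theorem~\ref{thm:game} gives (1). If $n<d-1$, first apply that case in dimension $n+1$. We obtain a group $Q'$ of type $F$ and an epimorphism $Q'\to Q$ whose kernel $K_2$ is of type $F_n$ but not $F_{n+1}$. By Theorem~\ref{thm:game}, a finite-index subgroup $G'\leq G$ maps onto $Q'$ with kernel $K_1$ of type $F_{d-1}$. The kernel $K$ of $G'\to Q$ fits into an exact sequence
\[1\to K_1\to K\to K_2\to1.\]
By Lemma~\ref{lem:ext}, it is of type $F_n$ but not $F_{n+1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Z}]
Apply Theorem~\ref{main} with $Q=\Z$ and $n=1,\dots,d-1$, and intersect the resulting subgroups. Each fibration restricts to a fibration of the intersection over $\Z$, with a commensurable kernel.
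\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BB}]
The right-angled Artin group $A_L$ is infinite and of type $F$. So a finite-index subgroup of $G$ maps onto it with kernel of type $F_{d-1}$. Compose with the map $A_L\to\Z$ that sends every generator to $1$. By Lemma~\ref{lem:ext}, for $n<d$ the kernel of the composite is of type $F_n$, or $FP_n(\Bbbk)$, exactly when the kernel of $A_L\to\Z$ is. The main theorem of \cite{BB} translates these properties into the stated conditions on $L$.
\end{proof}

\section{Further directions}\label{sec:further}

Theorem~\ref{main} accounts for every finite finiteness length, but it produces no kernel of type $F$. Over $\Z$ our groups have none: the count of cubes at the end of Section~\ref{sec:game} shows that their $d$th $\ell^2$-Betti number is positive, which excludes such a fibration \cite{Fis}. We have not determined which hyperbolic groups $Q$ are quotients of a hyperbolic group by an infinite normal subgroup of type $F$. Our game never uses the geometry of $Q$, and it always leaves top-dimensional cycles in the kernel.

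We also do not know whether the groups in Theorem~\ref{main} can be taken of finite index in hyperbolic right-angled Coxeter groups. The complex $X_0$ of Section~\ref{sec:branch} is already rich, so there are right-angled Coxeter groups with the same fibring property, but they are not hyperbolic. Branching removes large grids while leaving squares in the links. A natural test is whether the Coxeter groups of \cite{IMN}, once thick enough, virtually fibre over every group of type $F_3$ with finitely presented kernel.

\end{document}
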